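\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\d{{\rm d}}
\def\V{{\mathcal V}}
\def\En{{\mathcal E}}
\def\en{{\mathfrak e}}
\def\O{{\mathcal O}}
\def\eps{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator*{\av}{av}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}
\allowdisplaybreaks
\numberwithin{equation}{section}

\begin{document}

\title[Random surfaces with convex potentials]
{Localization and Gaussian free field limit for random surfaces with arbitrary even convex potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study real-valued random surfaces on $\Z^d$, $d\ge2$, with zero boundary values. The potential is an arbitrary even convex function: it may be flat on an interval, have corners, or take the value $+\infty$. We first show that the monotone drift of the Langevin equation is strictly monotone in an averaged sense. It follows that the covariance is dominated by the lattice Green function. We then construct an infinite volume state and prove that the rescaled surface converges to the Gaussian free field. In particular, a uniformly random real-valued Lipschitz function is localized in every dimension $d\ge3$, which answers a question going back to Brascamp, Lieb and Lebowitz, and it converges to the Gaussian free field in every dimension $d\ge2$.
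\end{abstract}

\maketitle

\section{Introduction}

A random surface is a height function $\phi:\Z^d\to\R$ whose energy is the sum of a potential $V$ over its nearest-neighbour differences. Universality predicts that its large scale fluctuations depend on $V$ only through one constant. This paper proves the prediction for all even convex potentials, with zero boundary values.

The problem was raised by Brascamp, Lieb and Lebowitz \cite{BLL}. If $\inf V''>0$, the Brascamp--Lieb inequality \cite{BL} bounds the covariance by the Green function, so the heights have bounded variance when $d\ge3$. If also $\sup V''<\infty$, convergence to the Gaussian free field was proved by Naddaf and Spencer \cite{NS}, using the representation of Helffer and Sj\"ostrand \cite{HS}. See also Giacomin, Olla and Spohn \cite{GOS}, Miller \cite{Mil}, and Armstrong and Wu \cite{AW}. Infinite volume states were classified by Funaki and Spohn \cite{FS} and, more generally, by Sheffield \cite{She}.

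Much less is known without uniform convexity. Biskup and Spohn \cite{BS} obtained the scaling limit for certain mixtures of Gaussians. Variance bounds were proved by Magazinov and Peled \cite{MagP} for convex potentials with $V''>0$ almost everywhere, by Dario \cite{Dar} for convex potentials whose second derivative grows like a power, and by Sellke \cite{Sel} under a positive lower bound on $V'$ on $(0,\infty)$.

None of these results covers the hammock potential, equal to $0$ on $[-1,1]$ and to $+\infty$ elsewhere. This example was singled out in \cite{BLL}; it describes a uniformly random Lipschitz function. Mi\l o\'s and Peled \cite{MP} proved a logarithmic lower bound for its variance in dimension two; see also Cohen-Alloro and Peled \cite{CP}. Is there a matching upper bound, is the surface localized for $d\ge3$, and is its scaling limit Gaussian? We know of no earlier answer to these questions, though we cannot exclude very recent independent work.

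Monotonicity also plays a role in the variational treatment of stochastic equations with monotone coefficients by Cheng and Liu \cite{CL}. There, strict monotonicity makes solutions started further and further in the past a Cauchy sequence, and the limit inherits the symmetries of the equation. A convex potential gives a Langevin equation with monotone drift, but strict monotonicity fails wherever $V$ is flat. We show that it holds on average, because the noise moves each gradient to places where $V$ bends. We then obtain an infinite volume state as a similar limit, with the boundary, instead of the initial time, sent to infinity.

Let us describe the results more precisely. Let $\Lambda\subset\Z^d$ be finite with connected complement, and consider
\begin{equation}\label{model}
\mu_\Lambda(\d\phi)\propto\exp\Big(-\sum_eV(\nabla\phi(e))\Big)\prod_{x\in\Lambda}\d\phi_x,\qquad \phi=0\text{ off }\Lambda .
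\end{equation}
Put $w=\sup\{t:V(t)\le V(0)+1\}$, and let $G_\Lambda$ be the Dirichlet Green function of the lattice Laplacian. Theorem \ref{dom} states that
\[
\Var\Big(\sum_xf_x\phi_x\Big)\le C_d\,w^2\sum_{x,y}f_xG_\Lambda(x,y)f_y ,
\]
where $C_d$ depends on the dimension only. Theorem \ref{clt} states that in dilates of a bounded convex domain the surface converges to a nondegenerate multiple of the Gaussian free field. We do not treat tilted boundary values, nonconvex potentials or level lines.

Several ideas come from earlier work. That fluctuations in time compensate for zeros of $V''$ was used in \cite{Dar}, following Mourrat and Otto \cite{MO} and Biskup and Rodriguez \cite{BR}. Percolation of good edges appears in \cite{MagP}, and rarity of extremal edges in \cite{MP,CP}. Our cell problem adapts the subadditive method of Armstrong and Smart \cite{AS} and of \cite{AW}. Deformations that leave extremal edges unchanged go back to Richthammer \cite{Ric} and \cite{MP}. The main new estimate is Proposition \ref{mono}, which holds uniformly over all even convex potentials.

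The paper is arranged in the following way. Section 2 fixes the setting and recalls variational facts about log-concave measures. Section 3 proves averaged strict monotonicity and the variance bound. Section 4 constructs the infinite volume state, and Section 5 studies a cell problem. The scaling limit is proved in Section 6. The last section contains two applications.

\section{Preliminaries}

\subsection{Random surfaces}
Edges are oriented in the coordinate directions, and $\nabla\phi(e)=\phi_y-\phi_x$ for $e=(x,y)$. We write $B_r(z)=z+\{-r,\dots,r\}^d$, $B_r=B_r(0)$ and $B_r(e)=B_r(x)\cup B_r(y)$. The outer vertex boundary of $B$ is $\partial B$, translations are denoted by $\tau_x$, and $\av$ is the arithmetic mean. Paths are self-avoiding nearest-neighbour paths; the prefix $*$ refers to $\ell^\infty$-adjacency. Throughout, $d\ge2$ and $\Lambda$ is finite with connected complement. Our only assumption on the potential is the following.

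\smallskip
(H) $V:\R\to[0,\infty]$ is even, convex, finite near $0$, not identically zero, and $V(0)=0$.
\smallskip

Then the width $w=\sup\{t:V(t)\le1\}$ lies in $(0,\infty)$, and by scaling we may assume $w=1$. Let $\V$ be the class of smooth potentials satisfying (H), $V(1)=1$ and $0<\inf V''\le\sup V''<\infty$. For $V\in\V$, convexity gives
\begin{equation}\label{V}
V\le1\text{ on }[-1,1],\quad {\rm e}^{-V(t)}\le {\rm e}^{1-|t|},\quad\int_\R {\rm e}^{-V}\le3,\quad\int_0^1V''\ge1 .
\end{equation}
Every $V$ of width one is an almost everywhere limit of potentials $V_n\in\V$. Indeed, mollify a Moreau envelope, add $t^2/n$, subtract the value at $0$, and rescale $t$ by a factor tending to one. For fixed $\Lambda$ the measures \eqref{model} then converge in total variation and with all moments, by \eqref{V} and dominated convergence.

We therefore assume $V\in\V$, except where (H) is mentioned. In Sections 3--5 the constants $C,c>0$ depend only on $d$. In particular they do not depend on $V$.

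\subsection{Variational approach}
Let ${\rm e}^{-H}\d\phi$ be a probability measure on $\R^m$, where $H$ is smooth and its Hessian lies between two positive constants. It is invariant for the equation $\d\phi=-DH(\phi)\d t+\sqrt2\,\d W$, where $D=(\partial_x)_x$ is the derivative in $\phi$. For a Lipschitz vector field $v:\R^m\to\R^m$ put
\[
\delta v=DH\cdot v-\sum_x\partial_xv_x,\qquad \En(v)=E\Big[\sum_x|Dv_x|^2+D^2H(v,v)\Big].
\]
The second term of $\En$ is the linearized monotonicity form of the drift, and the first comes from the noise. Integration by parts gives, for Lipschitz $F$,
\begin{equation}\label{ibp}
E[F\delta v]=E[DF\cdot v],\qquad E(\delta v)^2=E\Big[\sum_{x,y}\partial_yv_x\,\partial_xv_y+D^2H(v,v)\Big]\le\En(v).
\end{equation}
Equality holds for $v=D\Phi$, $\Phi\in C_c^\infty$, and the corresponding $\delta v$ are dense among centred functions in $L^2$; see \cite{CFM}. Hence we have the Helffer--Sj\"ostrand formula
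\begin{equation}\label{hs}
\Var F=\sup_v\big\{2E[DF\cdot v]-\En(v)\big\}.
\end{equation}
Let $\Theta$ be the trace of the covariance matrix. With a universal constant $C$,
\begin{equation}\label{kls}
\Var F\le C\Theta\,E|DF|^2,\qquad E|v|^2\le C\Theta\,\En(v).
\end{equation}
The first inequality holds for every log-concave measure \cite{KLS,Bob}. The second follows from the first and from $(Ev_x)^2\le\Var(\phi_x)\En(v)$. We also use Pr\'ekopa's theorem that marginals of log-concave functions are log-concave; see \cite{BL}.

For a surface on $\Lambda$, vector fields are extended by zero off $\Lambda$. For finite $B\subset\Z^d$, let $E_B$ be the expectation given the heights outside $B$, and $\Theta_B$ the trace of the conditional covariance. Put $D_B=(\partial_x)_{x\in B\cap\Lambda}$, $V''_e=V''(\nabla\phi(e))$ and
\[
\en_B(v)=\sum_{x\in B}|D_Bv_x|^2+\sum_{e\subset B}V_e''\,\nabla v(e)^2 .
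\]

\section{Averaged strict monotonicity and bounded fluctuations}

For later use, the lemmas and the proposition of this section allow an extra factor $\exp(-\lambda\sum_{x\in S}\phi_x^2)$ in \eqref{model}, where $S\subset\Lambda$ and $\lambda\ge0$.

\begin{lemma}\label{dens}
For every edge, $E{\rm e}^{|\nabla\phi(e)|/2}\le C$. Suppose that each of the edges $e_1,\dots,e_k$ has an endpoint $x_j\in\Lambda\setminus S$ which lies on none of the preceding edges. Then $(\nabla\phi(e_j))_j$ has a density bounded by $C^k\prod_j{\rm e}^{-V(t_j)}$.
\end{lemma}

\begin{proof}
Restrict the density to any linear subspace and normalize it. Let $t$ be the vector of the $2d$ gradients at a site. On its range, $t$ has a density $q(t)\prod_i{\rm e}^{-V(t_i)}$, where $q$ is even and log-concave, hence nonincreasing along rays. The product is at least ${\rm e}^{-2d}$ for $|t|_\infty\le1$, and always at most ${\rm e}^{1-|t|_\infty}$. Integrating along rays, we get
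\begin{equation}\label{ray}
P(|t|_\infty\le1/2)\ge c,\qquad E{\rm e}^{|t|_\infty/2}\le C .
\end{equation}
This proves the first assertion.

Let $p_j$ be the density of the first $j$ gradients, with $p_0=1$. The function $p_k(t)\prod_j{\rm e}^{V(t_j)}$ is even and log-concave, so it is at most $p_k(0)$. Apply \eqref{ray} at $x_j$, on the subspace where the first $j$ gradients vanish. On the event in \eqref{ray}, moving $\phi_{x_j}$ by at most $1/2$ costs energy at most $2d$, and it leaves the first $j-1$ gradients unchanged. Thus $p_j(0,\dots,0,s)\ge cp_j(0)$ for $|s|\le1/2$. Integrating gives $p_{j-1}(0)\ge cp_j(0)$, so $p_k(0)\le C^k$.
\end{proof}

For $0<\eps\le1/6$ define $T_\eps\in[1,1/\eps]$ by $V(T_\eps)=1/\eps$, and put
\[
t_\eps=(1-3\eps)T_\eps,\qquad X_\eps(t)=(|t|-t_\eps)_+/(\eps T_\eps).
\]
For $t_\eps<|t|\le T_\eps$ we have $X_\eps\le3$ and ${\rm e}^{-V}\le {\rm e}^{1-T_\eps/2}$. For $|t|\ge T_\eps$ we have $V(t)\ge|t|/(\eps T_\eps)=X_\eps+1/\eps-3$. Therefore
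\begin{equation}\label{steep}
\int_{|t|>t_\eps}{\rm e}^{X_\eps(t)/2-V(t)}\d t\le C\eps .
\end{equation}

\begin{definition}\rm
Fix a small $\eps_0$ and then a large integer $r_0$, both depending only on $d$, and write $T=T_{\eps_0}$.

(i) An edge is {\em $\eps$-steep} if $|\nabla\phi(e)|>t_\eps$. Let $N_x$ be the largest length of a path from $x$ at least half of whose edges are $\eps_0$-steep.

(ii) A site $x$ is {\em good} if $|\phi_z-\phi_x|\le(1-2\eps_0)T|z-x|_1+\sqrt{r_0}$ whenever $|z-x|_1\le r_0$. Otherwise it is {\em bad}.

(iii) Let $\mathcal C_e$ be the $*$-component of $e$ in the union of $e$ and the bad sites. Let $R_e$ be the least $r\in\{1,2,4,\dots\}$ such that $B_r(e)$ contains the $(r_0+2)$-neighbourhood of $\mathcal C_e$ in $\ell^\infty$.
\end{definition}

The event $\{R_e\le r\}$ depends only on the gradients in $B_r(e)$.

\begin{lemma}\label{tails}
If $S=\emptyset$, then $P(N_x\ge k)\le C{\rm e}^{-k}$. If $B_r(e)\cap S=\emptyset$, then $P(R_e>r)\le C{\rm e}^{-cr}$.
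\end{lemma}

\begin{proof}
Edges with no endpoint in $\Lambda$ have zero gradient and can be ignored. A union of disjoint paths is a union of two matchings, and Lemma \ref{dens} applies to every matching that avoids $S$. By \eqref{steep}, a path of length $k$ as in (i) exists with probability at most $(4d)^k(C\eps_0)^{k/4}\le {\rm e}^{-k}$.

Next put $X_e=X_{\eps_0}(\nabla\phi(e))$. For a matching with $k$ edges, expanding $\prod_e(1+({\rm e}^{X_e/2}-1))$ gives $E\exp(\frac12\sum X_e)\le(1+C\eps_0)^k$. By the Cauchy--Schwarz inequality, $E\exp(\frac14\sum X_e)\le {\rm e}^{k/8}$ for disjoint paths of total length $k$.

If $x$ is bad because of $z$, then $\sum X_e>|z-x|_1+\sqrt{r_0}$ along a fixed geodesic from $x$ to $z$. Hence $m$ sites at mutual distances larger than $2r_0$, whose $r_0$-neighbourhoods avoid $S$, are all bad with probability at most $(C{\rm e}^{-\sqrt{r_0}/4})^m$. Here $C$ is independent of $r_0$.

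If $R_e>r$ and $r$ is large, a bad $*$-path of diameter at least $r/4$ starts next to $e$ and stays in $B_{r/2}(e)$. Successive last exits from cubes of radius $2r_0$ select $m\ge cr/r_0$ such sites on it, consecutive ones being at distance $2r_0+1$. There are at most $(Cr_0)^{dm}$ choices. For large $r_0$ the union bound gives the claim.
\end{proof}

\begin{lemma}\label{good}
Let $e$ join $x\in\Lambda$ to $y$. Assume that $A=\Lambda\cap\{z:|z-x|_1<r_0\}$ does not meet $S$. Then for Lipschitz $F$,
\[
E_A\big[1_{\{x\text{ good}\}}F^2\big]\le C\,E_A\big[|D_AF|^2+V''_eF^2\big].
\]
\end{lemma}

\begin{proof}
Fix heights $b$ off $A$ which extend to a configuration $\phi^*$ in which $x$ is good. Put
\[
a={\rm sign}(\phi^*_x)\,(|\phi^*_x|-\sqrt{r_0}-T)_+,\qquad h(z)=(1-\eps_0)T(|z-x|_1-1)_+ .
\]
Then $|b_z-a|\le h(z)$ on $\partial A$. For $z\notin\Lambda$ this follows from goodness and $b_z=0$. For $|z-x|_1=r_0$ it follows from goodness because $r_0$ is large.

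Let $\kappa=\eps_0T/2\in[\eps_0/2,1/2]$, $I_y=[-\kappa,0]$, and $I_z=[0,\kappa]$ for $z\ne y$. Consider configurations $\psi^\pm$ equal to $a\pm h$ on $\partial A$, such that for $z\in A$ the number $\psi_z^\pm-a\mp h(z)$ lies in the upper, respectively lower, half of $I_z$. Then $\psi^-\le\psi^+$ and $|\nabla\psi^\pm|\le T$.

Let $H$ be the energy of the edges meeting $A$, so $H(\psi^\pm)\le C$. Convexity of $V$ gives $H(\phi\wedge\psi)+H(\phi\vee\psi)\le H(\phi)+H(\psi)$. Thus, if $\phi$ has boundary values $b$ and $m=(\phi\wedge\psi^+)\vee\psi^-$, then
\[
H(m)+H(\phi\vee\psi^+)+H(\phi\wedge\psi^-)\le H(\phi)+C .
\]
The three configurations on the left have boundary values $b$, $a+h$ and $a-h$. Moreover $m$ belongs to
\[
\Gamma_0=\{\phi_y\le\phi_z\le\phi_y+1\text{ for all neighbours $z$ of }x\}.
\]
The map $(\phi,\psi^+,\psi^-)\mapsto(m,\phi\vee\psi^+,\phi\wedge\psi^-)$ is a permutation of coordinates on each of at most $3^{|A|}$ pieces. The weight $W(\phi)=1+\sum_{z\in A}(\phi_z-a)^2$ satisfies $W(\phi)\le W(\phi\vee\psi^+)W(\phi\wedge\psi^-)$. By \eqref{V}, $\int W{\rm e}^{-H}\le C$ for the boundary values $a\pm h$. Integrating over $\phi,\psi^+,\psi^-$, we obtain
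\[
E_AW\le C\,E_A1_{\Gamma_0}.
\]
In particular $\Theta_A\le C$ and $E_A1_{\Gamma_0}\ge c$.

The event $\Gamma_0$ does not involve $\phi_x$. On it, the density of $\phi_x-\phi_y$ given all other heights lies between $c$ and $C$ on $[0,1]$. Since $\int_0^1V''\ge1$, every Lipschitz $f$ on $[0,1]$ satisfies
\[
\int_0^1f^2\le2\min f^2+2\int_0^1f'^2\le2\int_0^1(V''f^2+f'^2).
\]
So $\Gamma=\Gamma_0\cap\{0\le\phi_x-\phi_y\le1\}$ has conditional probability at least $c$, and $E_A[1_\Gamma F^2]\le CE_A[(\partial_xF)^2+V_e''F^2]$. Finally,
\[
E_AF^2\le CE_A(F-E_AF)^2+CE_A[1_\Gamma F^2],
\]
and \eqref{kls} bounds the first term.
\end{proof}

The next result is our substitute for strict monotonicity.

\begin{prop}\label{mono}
Let $B=B_r(e)$ be disjoint from $S$. For every vector field $v$,
\begin{align}
E_B\big[1_{\{R_e\le r\}}\nabla v(e)^2\big]&\le Cr^d(1+\Theta_B)\,E_B\en_B(v),\label{m1}\\
E\big[1_{\{R_e=r\}}|\nabla v(e)|\big]&\le C{\rm e}^{-cr}\big(E\en_B(v)\big)^{1/2}.\label{m2}
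\end{align}
Moreover $E\Theta_B^4\le Cr^{4(d+2)}$.
\end{prop}

\begin{proof}
For $z\in B$ let $m_z=\max_\gamma\min_{z'\in\gamma}v_{z'}$, where $\gamma$ runs over the paths in $B$ from $z$ to the inner boundary of $B$. Put $u=v-m\ge0$. Then $u=0$ on the inner boundary. Also $u=0$ off $\Lambda$, because the complement of $\Lambda$ is connected and $v$ vanishes on it.

For neighbours $z,z'$ we have $m_z\ge\min(v_z,m_{z'})$. Hence $m_z<m_{z'}$ implies $m_z=v_z$ and $m_{z'}-m_z\le v_{z'}-v_z$. It follows that $|\nabla u|\le|\nabla v|$. Also $|D_Bm_z|\le\max_{z'\in B}|D_Bv_{z'}|$ almost everywhere. Applying \eqref{kls} to the conditional measure, we find
\begin{equation}\label{peak}
E_B|u|^2\le Cr^d\,\Theta_B\,E_B\en_B(v).
\end{equation}
The field $u'$ constructed from $-v$ satisfies the same bound.

Suppose that $R_e\le r$. Let $\Sigma$ be the set of sites outside $\mathcal C_e$ which are $*$-adjacent to $\mathcal C_e$ and are joined to infinity by a path avoiding $\mathcal C_e$. This exterior boundary of a finite $*$-connected set is connected in the nearest-neighbour sense; see \cite[Lemma 2.23]{Kes} or \cite{Tim}. All sites of $\Sigma$ are good, and every path from $e$ to the inner boundary of $B$ meets $\Sigma$. Therefore, at both endpoints $x$ of $e$,
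\[
\min_\Sigma v-u'_x\le v_x\le\max_\Sigma v+u_x .
\]
The oscillation of $v$ on $\Sigma$ is at most $\sum|\nabla v(e')|$, summed over the edges $e'$ with good endpoints and $B_{r_0}(e')\subset B$. Lemma \ref{good} with $F=\nabla v(e')$ and \eqref{peak} now give \eqref{m1}.

For $z_0\in\partial B$ we have $\Theta_B\le\sum_{z\in B}E_B(\phi_z-\phi_{z_0})^2$, so the moment bound follows from Lemma \ref{dens}. By \eqref{m1}, the left side of \eqref{m2} is at most
\begin{equation}\label{cs}
\Big(E\big[Cr^d(1+\Theta_B)1_{\{R_e=r\}}\big]\Big)^{1/2}\big(E\en_B(v)\big)^{1/2}.
\end{equation}
Lemma \ref{tails} finishes the proof.
\end{proof}

\begin{theorem}\label{dom}
Assume {\rm(H)}. Let $F$ be a function of the gradients such that $|F(\eta)-F(\eta')|\le\sum_eg_e|\eta_e-\eta_e'|$. Then under $\mu_\Lambda$,
\[
\Var F\le C_d\,w^2\sum_eg_e^2 .
\]
In particular, $\Var(\sum_xf_x\phi_x)\le C_d\,w^2\langle f,G_\Lambda f\rangle$ for every $f:\Lambda\to\R$.
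\end{theorem}

\begin{proof}
By scaling and approximation we may take $V\in\V$. Each site lies in at most $Cr^d$ of the boxes $B_r(e)$. Summing \eqref{m2} over $r$ therefore gives
\begin{equation}\label{coer}
\sum_e\big(E|\nabla v(e)|\big)^2\le C\sum_e\sum_r{\rm e}^{-cr}E\en_{B_r(e)}(v)\le C\En(v).
\end{equation}
Since $|DF\cdot v|\le\sum_eg_e|\nabla v(e)|$, the first claim follows from \eqref{hs}. For the second, write $\sum_xf_x\phi_x=\sum_e\nabla(G_\Lambda f)(e)\nabla\phi(e)$.
\end{proof}

\section{The infinite volume state}

A gradient Gibbs measure is a law of heights modulo constants whose conditional laws in finite boxes are given by the energy in \eqref{model}.

\begin{prop}\label{state}
For each $V\in\V$ there is a gradient Gibbs measure $\mu$, invariant under all symmetries of $\Z^d$, with the following property. Fix $k$. As $R\to\infty$,
\begin{gather}
\av_{x\in B_R(z)}E_{\mu_\Lambda}\tau_xF-E_\mu F\to0,\label{loc}\\
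E_\mu\Big|\av_{x\in B_R}\tau_xF-E_\mu F\Big|\to0.\label{erg}
\end{gather}
The convergence is uniform in $V\in\V$, in measurable functions $|F|\le1$ of the gradients in $B_k$, and in $\Lambda\supset B_R(z)$ with $|\Lambda|\le R^{2d}$. Lemmas \ref{dens} and \ref{tails} and Proposition \ref{mono} hold for $\mu$, with $\Lambda=\Z^d$ and $S=\emptyset$.
\end{prop}

\begin{proof}
{\em Step 1.} Assume first that $F$ is also Lipschitz as in Theorem \ref{dom}, with $\sum_eg_e\le1$. Let $r\ge4k$ be large and $F_r=\av_{x\in B_r}\tau_xF$. We claim that there is a number $m_r$ with
\begin{equation}\label{forget}
E_{\mu_\Lambda}|F_r-m_r|\le Cr^{-1/3}\quad\text{whenever }\Lambda\supset B_{3r},\ |\Lambda|\le r^{10d}.
\end{equation}
Let $S$ be the inner boundary of $B_{2r}$, and let $\nu_\lambda$ be $\mu_\Lambda$ weighted by ${\rm e}^{-\lambda|\phi_S|^2}$. By Lemma \ref{dens}, $E|\phi|^2\le C|\Lambda|^3$ under $\nu_\lambda$. For the edges on which $F_r$ depends, \eqref{m2} applies to all radii up to $r/2$. By Lemma \ref{tails} and \eqref{kls}, the remaining part satisfies
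\[
E\big[1_{\{R_e>r/2\}}|\nabla v(e)|\big]\le C{\rm e}^{-cr}|\Lambda|^{3/2}\En(v)^{1/2}.
\]
As in Theorem \ref{dom} we obtain $\Var_{\nu_\lambda}F_r\le Cr^{-d}$ for all $\lambda\ge0$.

The marginal of $\phi_S$ has a density proportional to $q(b){\rm e}^{-\lambda|b|^2}$, with $q$ even and log-concave. Its Poincar\'e constant is at most $1/(2\lambda)$ by \cite{BL}. Hence $\Var(\lambda|\phi_S|^2)\le2\lambda E|\phi_S|^2\le|S|$, and
\[
\Big|\lambda\frac{\d}{\d\lambda}E_{\nu_\lambda}F_r\Big|=\big|\Cov(F_r,\lambda|\phi_S|^2)\big|\le Cr^{-1/2}.
\]
So the mean changes by at most $Cr^{-1/2}\log r$ between $\lambda=r^{-100d}$ and $\lambda=r^{100d}$.

At the first value, $\nu_\lambda$ is within $C/r$ of $\mu_\Lambda$ in total variation. To treat the second, note that \eqref{V} gives $q(b)\ge {\rm e}^{-C|\Lambda|}q(0)$ for $|b|_\infty\le1/2$. By log-concavity,
\[
{\rm e}^{-C|\Lambda||b|_\infty}\le q(b)/q(0)\le1\qquad\text{for }|b|_\infty\le1/2 .
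\]
Thus for $\lambda=r^{100d}$ the law of $\phi_S$ is within $C/r$ of a Gaussian law which does not depend on $\Lambda$. Given $\phi_S$, the law of $F_r$ does not depend on $\Lambda$ either. This proves \eqref{forget}.

{\em Step 2.} For $r^2\le R\le r^4$, average the translates of \eqref{forget} in $\Lambda=B_{3R}$. This gives $|m_R-m_r|\le Cr^{-1/3}$. Hence $m_r$ has a limit $m(F)$, and $|m_r-m(F)|\le Cr^{-1/3}$.

By tightness, the gradient laws $\av_{x\in B_R}\tau_x\mu_{B_{3R}}$ converge weakly to a measure $\mu$ with $E_\mu F=m(F)$. It is invariant under the lattice symmetries. It is Gibbs because the conditional laws depend continuously on the boundary values. The bounds of Lemma \ref{dens} pass to the limit, and the proofs of Lemma \ref{tails} and Proposition \ref{mono} use only these bounds and the conditional laws.

Averaging \eqref{forget} with $r=\lfloor\sqrt R\rfloor$ gives \eqref{loc}. For \eqref{erg}, apply the above to $G=\frac12|F_s-m(F)|$, with $r=8s$ and $\Lambda=B_{3r}$. This is allowed because the constants do not depend on $k$. By \eqref{forget} at scale $s$, we have $E_{\mu_\Lambda}\tau_xG\le Cs^{-1/3}$ for all $x\in B_r$. Thus $E_\mu G\le Cs^{-1/3}$.

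{\em Step 3.} Let $F$ be only measurable. Write $E_{B_k}F=N(b)/Z(b)$, where $Z(b)$ is the partition function in $B_k$ with boundary values $b$. The function ${\rm e}^{-V}$ has total variation $2$. Integrating along a spanning tree shows that $N$ and $Z$ are Lipschitz, with constants depending only on $k$ and $d$. So the preceding steps apply to a multiple of $N/\max(Z,\zeta)$, for each $\zeta>0$.

If no edge meeting $B_k$ is $\eps$-steep, then $Z(b)\ge\zeta(\eps,k,d)>0$. Hence $P(Z<\zeta)\to0$ uniformly as $\zeta\to0$, by Lemma \ref{dens} and \eqref{steep}. Finally, the variables $\tau_x(F-E_{B_k}F)$ are centred when $B_k(x)\subset\Lambda$, and under $\mu$ they are orthogonal at distances larger than $2k+2$. Both assertions follow.
\end{proof}

\section{The cell problem}

Let $Q$ be a cube, contained in $\Lambda$ if we work with $\mu_\Lambda$. Let $\rho_Q(e)$ be the largest $r$ with $B_r(e)\subset Q$, or $0$ if there is none. For $q\in\R^d$ write $q(e)=q_i$ when $e$ has direction $i$. For $\R^Q$-valued fields $v$, with no boundary condition, define
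\begin{gather*}
I^Q_e=1_{\{R_e\le\rho_Q(e)\}},\qquad J_Q^q(v)=\sum_eI^Q_e\,q(e)\nabla v(e),\\
\beta_Q(q)=\frac1{|Q|}\sup_vE_Q\big[2J^q_Q(v)-\en_Q(v)\big].
\end{gather*}
Since $V\in\V$, the Lax--Milgram lemma gives a unique maximizer $v_Q^q$ with $\sum_{x\in Q}v_x=0$ in the Sobolev space of the conditional measure. Our inequalities extend to this space by density. The maximizer is linear in $q$, and is a measurable function of the height differences in $Q\cup\partial Q$. We have $E_Q\en_Q(v_Q^q)=E_QJ^q_Q(v_Q^q)=|Q|\beta_Q(q)$ and
\begin{equation}\label{square}
E_Q\big[2J_Q^q(v)-\en_Q(v)\big]=|Q|\beta_Q(q)-E_Q\en_Q(v-v^q_Q).
\end{equation}

Use the bound \eqref{cs} with $E_Q$ in place of $E$, and sum over $e$ and dyadic $s\le\rho_Q(e)$ by the Cauchy--Schwarz inequality. This gives
\begin{equation}\label{K}
\Big(\sum_eE_Q\big[I^Q_e|\nabla v(e)|\big]\Big)^2\le K_Q|Q|\,E_Q\en_Q(v),
\end{equation}
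where $K_Q=C|Q|^{-1}\sum_{e,s}s^{2d+1}E_Q[(1+\Theta_{B_s(e)})1_{\{R_e=s\}}]$. Under both $\mu$ and $\mu_\Lambda$ we have $EK_Q^2\le C$. Hence $\beta_Q$ is a nonnegative quadratic form with
\begin{equation}\label{ui}
E\beta_Q(q)^2\le C|q|^4 .
\end{equation}
By symmetry, $E_\mu\beta_{B_r}(q)=b_r(V)|q|^2$ for a number $b_r(V)\in[0,C]$. Similarly, \eqref{m2} gives
\begin{equation}\label{layer}
\sum_eE\big[1_{\{\rho_e<R_e\le\rho'_e\}}|\nabla v(e)|\big]\le C\Big(\sum_e{\rm e}^{-c\rho_e}\Big)^{1/2}\big(E\en_U(v)\big)^{1/2}
\end{equation}
for any set of edges and any $0\le\rho_e\le\rho_e'\le\infty$ with $B_{\rho'_e}(e)\subset U$.

The {\em core} $Q^\circ$ of $Q=B_R(z)$ is the concentric cube of radius $R-\lceil2\sqrt R\rceil$. Put $\hat v^q_Q=v_Q^q-\av_{Q^\circ}v_Q^q$. This recentring leaves $\nabla v$ unchanged and does not increase $\sum_{x\in Q^\circ}|D_Qv_x|^2$.

\begin{prop}\label{cell}
Let $V_n\in\V$ be such that $b_r=\lim_nb_r(V_n)$ exists for every $r$, and let $\mu_n$ be the corresponding states. Then $\beta=\lim_rb_r$ exists. Furthermore, for all $q\in\R^d$ and $\kappa>0$,
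\[
\lim_{R\to\infty}\limsup_{n\to\infty}\av_{x\in B_R^\circ}\mu_n\big(|\hat v^q_{B_R}(x)-\beta q\cdot x|>\kappa R\big)=0 .
\]
\end{prop}

\begin{proof}
Let $|q|=1$, $Q=B_R$ and $v=v_Q^q$. Tile $\Z^d$ by cubes of radius $r\ll R$, and keep the tiles $Q'$ contained in $Q$. By \eqref{layer}, replacing $I_e^Q$ by the indicators of the tiles changes $\sum_eE[I_e^Q|\nabla v(e)|]$ by at most $\eta|Q|$, where $\eta=C(1/r+r/R)^{1/2}$. Since $\sum\en_{Q'}\le\en_Q$, identity \eqref{square} yields
\begin{equation}\label{defect}
\frac1{|Q|}\sum_{Q'}E\en_{Q'}(v-v^q_{Q'})\le b_r(V_n)-b_R(V_n)+2\eta .
\end{equation}
In particular $\limsup_Rb_R\le b_r+Cr^{-1/2}$, so $\beta$ exists.

Let $\xi(x)\in\R^d$ have as components the numbers $I_e^Q\nabla v(e)$, for the edges starting at $x$. By \eqref{K}, $E\av_Q|\xi|\le C$. Let $\Xi$ be the mean over $B_r$ of the analogous vector for $v^q_{B_r}$. Polarization gives $E\Xi=b_r(V_n)q$. By \eqref{m1} and H\"older's inequality, $E|\Xi|^{3/2}$ is bounded in terms of $r$ and $d$. Thus \eqref{erg} applies to $\Xi$ after truncation, uniformly in $n$.

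Average \eqref{defect} over the translates of the tiling and use \eqref{K}. We get
\[
\av_{z:B_r(z)\subset Q}E\Big|\av_{B_r(z)}\xi-\tau_z\Xi\Big|\le C\big(|b_r(V_n)-b_R(V_n)|+\eta\big)^{1/2}.
\]
Let $\tilde\xi$ and $\tilde v$ be obtained by averaging $\xi$ and $v$ first over cubes of radius $r$ and then over cubes of radius $s$. By the last display and \eqref{erg}, $E\av_{Q^\circ}|\tilde\xi-\beta q|\to0$ as $n,R,s,r\to\infty$, in this order.

By Lemma \ref{tails}, with probability tending to one, $I_e^Q=1$ for all edges within distance $\sqrt R$ of $Q^\circ$. On this event $\nabla\tilde v=\tilde\xi$ in $Q^\circ$, and $\av_{Q^\circ}|v-\tilde v|\le C(r+s)\av_Q|\xi|$. The $\ell^1$ Poincar\'e inequality in $Q^\circ$ then gives
\[
\frac1R\av_{x\in Q^\circ}|\hat v_Q^q(x)-\beta q\cdot x|\le C\av_{Q^\circ}|\tilde\xi-\beta q|+C\frac{r+s}R\av_Q|\xi| .
\]
The claim follows from Markov's inequality.
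\end{proof}

\section{Convergence to the Gaussian free field}

Fix a potential of width one satisfying (H). Choose $V_n\in\V$ whose measures \eqref{model} are within $1/n$ of those of the given potential in total variation, for all $\Lambda\subset B_n$. Passing to a subsequence preserves this property, so we may assume that Proposition \ref{cell} applies. This defines $\beta$.

Let $\O\subset\R^d$ be bounded, open and convex, and let $\Lambda=\Lambda_L=L\O\cap\Z^d$. Its complement is connected. In the lemmas below the potential is $V_{n(L)}$, where $n(L)\to\infty$ and $\Lambda_L\subset B_{n(L)}$. Fix $h\in C_c^\infty(\O)$ and put
\[
h_L(x)=Lh(x/L),\qquad\ell(\phi)=\sum_e\nabla h_L(e)\nabla\phi(e),\qquad\sigma^2=\beta\int|\nabla h|^2 .
\]
Constants may now depend on $h$ and $\O$. For $Q=B_r(z)$ let $q_Q=\nabla h(z/L)$. Cover the support of $h$ by small cubes and use \eqref{loc} and \eqref{ui}. For fixed $r$ this gives
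\begin{equation}\label{mean}
\lim_{L\to\infty}L^{-d}\sum_{z:\,Q=B_r(z)\subset\Lambda}E\beta_Q(q_Q)=b_r\int|\nabla h|^2 .
\end{equation}

\begin{lemma}\label{upper}
We have $\limsup_LL^{-d}\Var\ell(\phi)\le\sigma^2$.
\end{lemma}

\begin{proof}
By \eqref{coer}, the supremum in \eqref{hs} may be restricted to $\En(v)\le CL^d$. Tile $\Z^d$ by cubes of radius $r$. By \eqref{coer} and \eqref{layer},
\[
\Big|E\ell(v)-\sum_{Q\subset\Lambda}EJ_Q^{q_Q}(v)\Big|\le CL^d(r^{-1/2}+r/L).
\]
Since $\En(v)\ge\sum_QE\en_Q(v)$, we obtain
\[
\Var\ell(\phi)\le\sum_{Q\subset\Lambda}|Q|E\beta_Q(q_Q)+CL^d(r^{-1/2}+r/L).
\]
Average over the translates of the tiling, use \eqref{mean}, and let $r\to\infty$.
\end{proof}

For the converse we need fields which do not stretch edges where $V''$ is uncontrolled. Let $\omega$ be the even function equal to $1$ on $[0,t_{\eps_0}]$, equal to $0$ on $[(1-\eps_0)T,\infty)$, and linear in between. Then
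\begin{equation}\label{omega}
|\omega'|\le C,\qquad\int V''\omega^2\le2V'((1-\eps_0)T)\le C .
\end{equation}
Write $\omega_e=\omega(\nabla\phi(e))$ and $\omega(\gamma)=\sum_{e\in\gamma}\omega_e$. By Lemma \ref{dens}, $E[V''_e\omega_e^2]\le C$ for every edge meeting $\Lambda$.

Let $Y_x=\max_\gamma(|\gamma|-2\omega(\gamma))$, over all paths from $x$, including the trivial one. At least half of the edges of a maximizer are $\eps_0$-steep. Hence $0\le Y_x\le N_x$ and $|DY_x|\le CN_x$. Also $|\partial_zY_x|\le C$ for all $z$.

\begin{lemma}\label{tangent}
Let $g:\Z^d\to\R$ vanish off $\Lambda$ and satisfy $|\nabla g|\le M$. There is a Lipschitz vector field $\psi=\Psi[g]$, vanishing off $\Lambda$, such that
\[
|\nabla\psi(e)|\le4M\omega_e,\qquad|\psi_x-g(x)|\le4MY_x,\qquad|D\psi_x|\le CMN_x ,
\]
and $\partial_z\psi_x=0$ almost everywhere on $\{4Y_x<|z-x|_1\}$. If $g\ge0$, then $0\le\psi\le g$.
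\end{lemma}

\begin{proof}
Let $\psi=\max(\psi^0,\psi^1)$, where
\[
\psi^0_x=\min_{y}\min_{\gamma:x\to y}\big(g(y)+4M\omega(\gamma)\big),\qquad\psi^1_x=-4M\min_{\gamma:x\to\Z^d\setminus\Lambda}\omega(\gamma).
\]
The gradient bound is clear. Since $\psi^0\le g$, we have $\psi=0$ off $\Lambda$, and the last assertion holds.

An optimal path for $\psi_x^0$ has $4\omega(\gamma)\le|\gamma|$. So $|\gamma|\le2Y_x$ and $\psi_x^0\ge g(x)-2MY_x$. If $\psi^1_x\ge\psi^0_x$, an optimal path for $\psi^1_x$ satisfies $|g(x)|\le M|\gamma|$ and therefore $4\omega(\gamma)\le|\gamma|+2Y_x$. Thus $|\gamma|\le4Y_x$. In either case $\psi_x$ is attained on a path of length at most $4Y_x$, which gives the remaining bounds.
\end{proof}

\begin{lemma}\label{rec}
For every $\eta>0$ and all large $L$ there is a Lipschitz vector field $u$ such that
\[
E(\delta u)^2\le(\sigma^2+\eta)L^d,\qquad\max_xE|u_x-\beta h_L(x)|\le C_\eta .
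\]
\end{lemma}

\begin{proof}
{\em Step 1: construction.} Put $g=\beta h_L$ and $\psi=\Psi[g]$. Tile $\Z^d$ by cubes of large radius $R$. For each tile $Q=B_R(z)\subset\Lambda$ let $v=g(z)+\hat v_Q^{q_Q}$ on $Q$. For fixed $L$, we can approximate $v$ arbitrarily well in the norm $(E[|v|^2+\en_Q(v)])^{1/2}$ by Lipschitz functions of the heights in $Q\cup\partial Q$. We do so and suppress the error. We have no bound on the derivatives of $v$ in the heights on $\partial Q$, and a cutoff will make them drop out.

Let $\chi_Q$ be the piecewise linear function of $\max_{y\in\partial Q}Y_y$ which equals $1$ below $\sqrt R/8$ and $0$ above $\sqrt R/4$. On $Q$ define
\[
\theta=\chi_Q\,\Psi\big[{\rm dist}(\cdot,\Z^d\setminus Q^\circ)\big],\qquad u_x={\rm median}(\psi_x-\theta_x,\,v_x,\,\psi_x+\theta_x).
\]
Outside these tiles put $u=\psi$. Then $u=\psi$ off the cores, and $|u_x-g(x)|\le C(N_x+R)$. This gives the second assertion once $R$ is fixed. The derivative of $\chi_Q$ vanishes outside an event of probability at most $CR^d{\rm e}^{-\sqrt R/8}$. So Lemma \ref{tails} gives $E(|D\psi_x|+|D\theta_x|)^4\le C$, uniformly in $R$.

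{\em Step 2: the energy.} Call $x$ {\em regular} if it lies in a core and $|v_x-\psi_x|<\theta_x$. If $x\in Q^\circ$ is regular, then $Du_x=Dv_x$ and $\chi_Q>0$. By Lemma \ref{tangent}, it follows that $\partial_xu_y=\partial_x\psi_y=0$ for all $y\in\partial Q$. These pairs $\{x,y\}$ contribute nothing to $\sum\partial_yu_x\partial_xu_y$. For all other pairs we use $2ab\le a^2+b^2$.

At an irregular site, $|Du_x|\le|D\psi_x|+|D\theta_x|$ almost everywhere. On an edge of a tile, $|\nabla u|\le\max(|\nabla v|,C\omega_e)$, and $\nabla u=\nabla v$ if both endpoints are regular. Call an edge irregular if one of its endpoints is. Then \eqref{ibp} gives
\begin{align}\label{en}
E(\delta u)^2\le{}&\sum_Q|Q|E\beta_Q(q_Q)+C\sum_{x\in\Lambda}P(x\text{ irregular})^{1/2}\\
&+C\sum_{e\cap\Lambda\ne\emptyset}E\big[V_e''\omega_e^21_{\{e\text{ irregular}\}}\big].\nonumber
\end{align}

{\em Step 3: irregular sites.} Fix $\kappa>0$. Call $x\in Q^\circ$ {\em deep} if its distance from $\Z^d\setminus Q^\circ$ is at least $3\kappa R$. For large $R$ and then large $L$, at most $C\kappa L^d$ sites of $\Lambda$ are not deep. A deep site $x$ is regular as soon as
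\begin{equation}\label{suff}
\max_{Q\cup\partial Q}Y\le\sqrt R/8\quad\text{and}\quad|v_x-g(x)|\le2\kappa R .
\end{equation}
Let $\Gamma_x$ be the event that \eqref{suff} holds with both right sides halved, and put $p=L^{-d}\sum_{x\text{ deep}}P(\Gamma_x^c)$. On $Q$ we have $|g(x)-g(z)-\beta q_Q\cdot(x-z)|\le CR^2/L$. Apply Lemma \ref{tails}, \eqref{loc}, and Proposition \ref{cell} for the $d$ coordinate vectors. They show that the average of $p$ over the translates of the tiling tends to zero as $L\to\infty$ and then $R\to\infty$. The second term of \eqref{en} is at most $C(\kappa+p)^{1/2}L^d$.

{\em Step 4: irregular edges.} The variables $V_e''\omega_e^2$ need not be uniformly integrable, so the last term of \eqref{en} requires a separate argument. Edges with an endpoint that is not deep contribute at most $C\kappa L^d$. Let $e=(x,y)$ have deep endpoints, and let $\eps\le\eps_0/3$.

If $\omega_e>0$, then $e$ is not $\eps$-steep. For any other edge $e'$ at $x$, Lemma \ref{dens}, \eqref{steep} and \eqref{omega} give $E[V_e''\omega_e^21_{\{e'\ \eps\text{-steep}\}}]\le C\eps$. It remains to consider configurations with no $\eps$-steep edge at $x$.

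Let $\phi^s$ be $\phi$ with $s$ added to $\phi_x$. For such configurations and $|s|\le\eps$, the density at $\phi$ is at most ${\rm e}^{2d/\eps}$ times the density at $\phi^s$. Change variables and use \eqref{omega}. For every $G\ge0$ we get
\begin{equation}\label{trace}
E\Big[V_e''\omega_e^2\,1_{\{\text{no $\eps$-steep edge at }x\}}\int_{-\eps}^\eps G(\phi^s)\d s\Big]\le C_\eps EG .
\end{equation}
Take
\[
G=\frac1{2\eps}1_{\Gamma_x^c\cup\Gamma_y^c}+\frac1{\kappa R}\big(|\partial_xv_x|+|\partial_xv_y|\big).
\]
Suppose that the integral in \eqref{trace} is less than $1$. Then some $\phi^s$ lies in $\Gamma_x\cap\Gamma_y$. Between $\phi^s$ and $\phi$, the values $v_x$ and $v_y$ change by at most $\kappa R$, and each $Y$ changes by at most $C$. So \eqref{suff} holds at both endpoints, and $e$ is regular. Thus the integral dominates the indicator in \eqref{en}.

Since $\sum_Q|Q|E\beta_Q(q_Q)\le CL^d$, the last term of \eqref{en} is at most
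\[
L^d\big(C\kappa+C\eps+C_\eps(p+(\kappa R)^{-1})\big).
\]
Average \eqref{en} over the translates of the tiling and use \eqref{mean}. Choose $\kappa$ and $\eps$ small, then $R$ large, then $L$ large. At least one translate gives the required bound.
\end{proof}

\begin{theorem}\label{clt}
Let $d\ge2$ and assume {\rm(H)}. There is a constant $\beta=\beta(V,d)$, with $c_dw^2\le\beta\le C_dw^2$, such that the following holds. For every bounded open convex $\O\subset\R^d$ and every $f\in C(\overline\O)$, under $\mu_{\Lambda_L}$,
\[
L^{-1-d/2}\sum_{x\in\Lambda_L}f(x/L)\phi_x\longrightarrow N\Big(0,\ \beta\int_\O f\,(-\Delta_\O)^{-1}f\Big)
\]
in distribution as $L\to\infty$. Here $\Delta_\O$ is the Dirichlet Laplacian. By linearity in $f$, all finite-dimensional distributions converge to those of $\sqrt\beta$ times the Gaussian free field in $\O$.
\end{theorem}

\begin{proof}
We may take $w=1$ and work with the potentials $V_{n(L)}$. Let $u$ be given by Lemma \ref{rec}. The lattice Laplacian of $h_L$ is $O(1/L)$. So summation by parts shows that $L^{-d}\ell(u)\to\sigma^2$ in $L^1$. By evenness $E\ell(\phi)=0$. By \eqref{ibp} and Lemma \ref{upper},
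\[
E(\ell(\phi)-\delta u)^2=\Var\ell(\phi)-2E\ell(u)+E(\delta u)^2\le(\eta+o(1))L^d .
\]
Put $W=L^{-d/2}\ell(\phi)$. Using \eqref{ibp} once more, we obtain
\begin{align*}
E[W{\rm e}^{itW}]&=it\,E[L^{-d}\ell(u){\rm e}^{itW}]+O(\sqrt\eta)+o(1)\\
&=it\sigma^2E{\rm e}^{itW}+O(\sqrt\eta)+o(1),
\end{align*}
locally uniformly in $t$. As $\eta$ is arbitrary, the characteristic function $\varphi_L$ of $W$ satisfies $\varphi_L'+\sigma^2t\varphi_L\to0$ locally uniformly. Hence $W\to N(0,\sigma^2)$.

Now let $f\in C(\overline\O)$. The standard convergence of finite differences on convex domains gives
\[
L^{-2-d}\langle f(\cdot/L),G_{\Lambda_L}f(\cdot/L)\rangle\to\|f\|_{H^{-1}(\O)}^2 .
\]
By Theorem \ref{dom}, the variable in the statement therefore differs from $W$ by at most $C_d\|f+\Delta h\|_{H^{-1}(\O)}+o(1)$ in $L^2$. Since $\Delta C_c^\infty(\O)$ is dense in $H^{-1}(\O)$, the convergence follows.

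We already know that $\beta\le C_d$. For the lower bound fix one $\O$ and one $h\ne0$, and take $\psi=\Psi[h_L]$. Then $\En(\psi)\le CL^d$ and $L^{-d}E\ell(\psi)\to\int|\nabla h|^2$. By \eqref{hs}, $\Var\ell(\phi)\ge cL^d$ for large $L$. Lemma \ref{upper} gives $\beta\ge c_d$.
\end{proof}

\section{Applications}

\subsection{Random Lipschitz functions}
Let $\phi$ be uniformly distributed on the polytope
\[
\{\phi:\Z^d\to\R:\ \phi=0\text{ off }\Lambda,\ |\nabla\phi(e)|\le1\text{ for all }e\}.
\]

\begin{theorem}
{\rm(1)} If $d\ge3$, then $\Var\phi_x\le C_d$ for all $x$ and all finite $\Lambda$ with connected complement. If $d=2$, then $\Var\phi_x\le C\log(2+{\rm diam}\,\Lambda)$.

{\rm(2)} For every $d\ge2$, the surface on $\Lambda_L$ converges, in the sense of Theorem \ref{clt}, to a positive multiple of the Gaussian free field.
\end{theorem}

\begin{proof}
The hammock potential satisfies (H) with $w=1$. Apply Theorem \ref{dom} with the usual bounds on $G_\Lambda(x,x)$, and Theorem \ref{clt}.
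\end{proof}

\subsection{Power potentials with a flat bottom}
Let $V(t)=(|t|-a)_+^p$, where $a\ge0$ and $p\ge1$. The case $a=0$, $p=1$ is the continuous solid-on-solid model. Condition (H) holds with $w=1+a$. Thus the covariance is at most $C_d(1+a)^2G_\Lambda$ as a quadratic form, and the scaling limit is a Gaussian free field. Its variance parameter is comparable to $(1+a)^2$, uniformly in $a$ and $p$.

\end{document}
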